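\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\def\tr{\operatorname{tr}}
\def\dv{\operatorname{div}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\D{\mathcal{D}}
\def\N{\mathcal{N}}
\def\A{\mathcal{A}}
\def\F{\mathcal{F}}
\def\S{\mathcal{S}}
\def\AD{\mathrm{A\!D}}

\begin{document}
\title{Airy--Dyson fields and the threefold way}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An Airy$_\beta$ field is a family of random spectra, indexed by a metric space, any two of which are distributed as two sections of the Airy$_\beta$ line ensemble. For $\beta=1,2$, such a field on the $\ell_1$ plane arises from the corners of time-dependent Wigner matrices. We show that planar fields exist for every $\beta>0$, whereas fields on $\ell_1^d$ exist for all $d$ only if $\beta=1,2,4$. For each of these three values, there is exactly one isometry-invariant field on Hilbert space. No matrices are assumed: a Jordan algebra is reconstructed from the two-point distributions.
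\end{abstract}

\section{Introduction}

Fix $\beta>0$, and let $\lambda^N(t)=(\lambda_1(t)\geq\dots\geq\lambda_N(t))$ be the stationary solution of
\begin{equation}\label{eq:dbm}
d\lambda_i=dB_i+\frac\beta2\Big\{\sum_{j\neq i}\frac1{\lambda_i-\lambda_j}-N^{1/3}-\frac{\lambda_i}{2N^{1/3}}\Big\}dt
\end{equation}
(see \cite{CL} for $\beta<1$). This is Dyson Brownian motion in the coordinates of the spectral edge. It is reversible with respect to the density
\begin{equation}\label{eq:gbe}
\frac1Z\prod_{i<j}(\lambda_i-\lambda_j)^\beta\exp\Big\{-\frac{\beta}{4N^{1/3}}\sum_i(\lambda_i+2N^{2/3})^2\Big\}~.
\end{equation}
Gorin, Xu, and Zhang \cite{GXZ} and Huang and Zhang \cite{HZ} proved that, for every $\beta>0$, the processes $\lambda^N$ converge in distribution to the Airy$_\beta$ line ensemble $\lambda^\infty=(\lambda_1\geq\lambda_2\geq\cdots)$. (The time variable of \cite{HZ} is our $\beta t/2$.) At a fixed time, its points are almost surely distinct \cite{RRV}.

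Let $T$ be a set with a distance function $d$, and let $N\leq\infty$. A family of random decreasing sequences $(\Lambda(x))_{x\in T}$ is called an \emph{$(N,\beta)$-field} if
\begin{equation}\label{eq:field}
\big(\Lambda(x),\Lambda(y)\big)\overset{\mathrm{distr}}{=}\big(\lambda^N(0),\lambda^N(d(x,y))\big)\qquad(x,y\in T)~.
\end{equation}
For $N=\infty$, we call it an \emph{Airy$_\beta$ field}. Only the distributions of pairs are prescribed. We consider two kinds of index sets: $\ell_1^d=(\R^d,\|x-y\|_1)$, and the space $\R^\infty$ of finitely supported sequences with the \emph{squared} Euclidean distance $|x-y|^2$. Every finite subset of $\ell_1^d$ embeds isometrically in $\R^\infty$.

\paragraph{Example 1: Correlated Gaussian matrices} Let $V$ be a simple Euclidean Jordan algebra of rank $N\geq2$ and Peirce constant $\beta$, with the inner product $\tr(u\circ v)$. By the classification of Jordan, von Neumann, and Wigner \cite{JNW,FK}, such an algebra exists exactly when
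\begin{equation}\label{eq:list}
\beta\in\{1,2,4\}~,\quad\text{or}\quad N=3,\ \beta=8~,\quad\text{or}\quad N=2,\ \beta\in\mathbb N~,
\end{equation}
and it is then unique. For $\beta=1,2,4$, it consists of the real, complex, or quaternionic self-adjoint matrices. Let $H(x)$ be the centred Gaussian field in $V$ with covariance
\[ \frac{2N^{1/3}}{\beta}\exp\Big\{-\frac{\beta\,d(x,y)}{4N^{1/3}}\Big\}\,\mathrm{Id}~; \]
this kernel is positive definite on $\ell_1^d$ and on $\R^\infty$. The formula for the radial part of the Laplacian \cite[Chapter VI]{FK} shows that the eigenvalues of $H(x)$, shifted by $-2N^{2/3}$, form an $(N,\beta)$-field.

\paragraph{Example 2: Corners of time-dependent Wigner matrices} For $\beta=1,2$, Sodin \cite{Sodin} constructed the edge limit $\AD_\beta(s,t)$ of a Wigner matrix as a function of time and of the size of the corner. He showed that its law depends only on the $\ell_1$ distances between the points $(s,t)$. Up to a dilation of the plane, it is an Airy$_\beta$ field on $\ell_1^2$.

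\vspace{2mm}\noindent
The discussion in \cite{Sodin} ends with the extension to other values of $\beta$, and points to Edelman's formalism of ghosts and shadows \cite{E} as a possible route. With one parameter, the extension is the line ensemble $\lambda^\infty$. Our subject is the case of several parameters. The first theorem states that two parameters are always possible.

\begin{thm}\label{thm:plane}
For every $\beta>0$ and $N\leq\infty$, there is a translation-invariant $(N,\beta)$-field on $\ell_1^2$ in which every $\lambda_j(s,t)$ is continuous, and the restriction of which to every $\ell_1$ geodesic is distributed as $\lambda^N$.
\end{thm}

In high dimension the situation is entirely different.

\begin{thm}\label{thm:three}
An Airy$_\beta$ field exists on $\ell_1^d$ for every $d$ if and only if $\beta\in\{1,2,4\}$. For $2\leq N<\infty$, an $(N,\beta)$-field exists on $\ell_1^d$ for every $d$ if and only if \eqref{eq:list} holds.
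\end{thm}

Thus Dyson's three values can be read off from the two-time distributions of the line ensembles, without reference to eigenvectors or to a symmetry group. Theorem~\ref{thm:three} also limits any rigorous version of the ghost formalism. Suppose that independent Gaussian ghost matrices could be combined linearly, that all the combinations had real spectra on one probability space, and that correlated pairs were related by the Dyson flow. Then Example~1 would produce a field on every $\ell_1^d$. Outside \eqref{eq:list}, this is impossible.

For the three classical values, the pairs determine everything else. Call a field \emph{invariant} if its finite-dimensional marginals depend only on the distances between the points.

\begin{thm}\label{thm:unique}
For $\beta\in\{1,2,4\}$, there is exactly one law of an invariant Airy$_\beta$ field on $\R^\infty$.
\end{thm}

By tightness, any sequence of invariant random families of spectra on $\R^\infty$ whose two-point marginals converge to those of the line ensemble converges to this field in all its marginals. In particular, this is true of Example~1. For $\beta=1,2$, the parameters enter the moment computation of \cite[Sections 2--3]{Sodin} only through one factor for each edge of a diagram; applied to Example~1, that computation exhibits $\AD_\beta$ as a planar section of the field of Theorem~\ref{thm:unique}. This remark is not used below.

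Three questions remain open. We do not know the largest dimension in which an Airy$_\beta$ field exists for $\beta\neq1,2,4$. We do not claim that the field constructed in Theorem~\ref{thm:plane} coincides with $\AD_\beta$ for $\beta=1,2$. Finally, uniqueness is proved on $\R^\infty$, and not on $\ell_1$.

\subsection{Previous results}

\paragraph{One parameter} Before \cite{GXZ,HZ}, the edge limit of \eqref{eq:dbm} was obtained for $\beta\geq1$ by Landon \cite{L}; see \cite{HXX} for recent universality results. Characterisation theorems are due to Aggarwal and Huang \cite{AH} (the Brownian Gibbs property, $\beta=2$), to Huang and Zhang \cite{HZ} (the evolution of the Stieltjes transform, which we use), and, at a fixed time, to Bourgade and Huang \cite{BH} (loop equations).

\paragraph{Several parameters} The global fluctuations of general families of submatrices were found by Borodin \cite{B}. For general $\beta$, time and corners are combined in the multilevel process of Gorin and Shkolnikov \cite{GS}; as remarked in \cite{GXZ}, the methods of that paper reach its monotone sections but not its full distribution. Fields which are Markov along monotone paths go back to Pickard \cite{P}. Related constructions are the twisted sheets of Norris \cite{No}, the two-parameter Bessel processes of Hirsch and Song \cite{HS}, and the processes on time-like graphs of Burdzy and Pal \cite{BP}. Our construction rests on the formula for the gradient of a diffusion semigroup, as in Bismut \cite{Bi}.

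\paragraph{Matrix models for general $\beta$} The tridiagonal model of Dumitriu and Edelman \cite{DE} and the diffusive model of Allez, Bouchaud, and Guionnet \cite{ABG} describe one spectrum or one trajectory. The conjectural $\beta$-addition (see Gorin and Marcus \cite{GM}) concerns two matrices and their sum, and is compatible with Theorem~\ref{thm:three}.

\paragraph{The values $1,2,4$} Dyson \cite{D} derived them from the symmetries of a Hilbert space. The list \eqref{eq:list} also occurs in the theory of isoparametric submanifolds, developed by Cartan \cite{Ca}, M\"unzner \cite{Mu}, and Thorbergsson \cite{Th}. There the ambient Euclidean space is given, whereas here it has to be produced from the distributions. Once it is available, we borrow two tools from that theory: the Riccati equation along normals, and O'Neill's computation \cite{ON} for a submersion with a flat base. The iterated gradients used throughout are those of Bakry and \'Emery \cite{BE} and Ledoux \cite{Le}.

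\subsection{Plan of the following sections}

Section~\ref{s:pre} collects the properties of the line ensemble that we need. The planar construction is in Section~\ref{s:plane}. In Section~\ref{s:jordan}, we show that a polynomial map which carries the Laplacian to the Dyson operator comes from a Jordan algebra.

Such a map is produced twice. In Section~\ref{s:l1}, it is obtained from a field on $\ell_1$ by magnifying a collision of several particles and taking mixed differences. In Section~\ref{s:hilbert}, it is obtained from the Taylor series of a field on $\R^\infty$ at a typical point; this gives enough information to compute all the derivatives of the mixed moments. The theorems are assembled in Section~\ref{s:pf}.

\paragraph{Notation} Constants $C,c$ may depend on $\beta$ and change from line to line. We write $\eta=|\operatorname{Im}w|$, and $\|\cdot\|_q$ for the norm in $L^q$ of the probability space. Tensors are measured in the Hilbert--Schmidt norm $\|\cdot\|$.

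\section{Stieltjes transforms and iterated gradients}\label{s:pre}

For a diffusion operator $L$, set
\[ \Gamma_0(f,g)=fg~,\qquad \Gamma_{j+1}(f,g)=L\Gamma_j(f,g)-\Gamma_j(Lf,g)-\Gamma_j(f,Lg)~,\qquad\Gamma=\Gamma_1~. \]
For $L=\frac12\Delta$ on a Euclidean space, $\Gamma_j(f,g)=\langle\nabla^jf,\nabla^jg\rangle$. The Dyson operator
\[ \D=\frac12\sum_{i=1}^k\partial_i^2+\frac\beta2\sum_{i\neq j}\frac{\partial_i}{\lambda_i-\lambda_j} \]
acts on the algebra $\S_k$ of symmetric polynomials in $k$ variables and lowers the degree by two. If $p_m=\sum\lambda_i^m$ and $p$ is homogeneous of degree $m$, then
\begin{equation}\label{eq:euler}
\Gamma(p_2,p)=2mp~,\qquad\Gamma_2(p_2,p)=4\D p~,\qquad \D p_2=D:=k+\beta\tbinom k2~.
\end{equation}

Let $\N$ be the space of functions
\[ Y(w)=c+c'w+\sum_i\Big(\frac1{\lambda_i-w}-\frac{\lambda_i}{1+\lambda_i^2}\Big)\qquad\Big(c,\lambda_i\in\R,\ c'\geq0,\ \sum_i\frac1{1+\lambda_i^2}<\infty\Big)~, \]
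with locally uniform convergence off the real axis. The sets $\{|Y(w)|\leq R\}$ are compact, convergence in $\N$ implies local convergence of the poles, and $|Y^{(a)}(w)|\leq a!\,|Y(w)|/\eta^a$. Let $\A$ be the algebra generated by the evaluations $Y^{(a)}(w)$, $w\notin\R$. A \emph{test function} is a finite sum of functions $\varphi(Y(w_1),\dots,Y(w_r))$ with $\varphi\in C_c^\infty(\mathbb C^r)$; test functions are dense in $C_0(\N)$.

By It\^o's formula, $Y_t^N(w)=N^{1/3}+\sum_i(\lambda^N_i(t)-w)^{-1}$ evolves according to the diffusion operator $L_N$ specified by
\begin{equation}\label{eq:L}
\begin{split}
L_NY(w)&=\frac\beta2\Big\{YY'-\frac12+\frac{Y+wY'}{2N^{1/3}}\Big\}+\frac{2-\beta}4Y''~,\\
\Gamma(Y(w),Y(w'))&=\partial_w\partial_{w'}\frac{Y(w)-Y(w')}{w-w'}=\sum_i\frac1{(\lambda_i-w)^2(\lambda_i-w')^2}~.
\end{split}
\end{equation}
This makes sense also for $N=\infty$. The operator $L_N$ preserves $\A$ and maps test functions into $C_c(\N)$.

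The next lemma is essentially contained in \cite{HZ}; its short proof uses the loop equation as in \cite{BMP}.

\begin{lemma}\label{l:Y}
The processes $Y^N$ converge, in the sense of finite-dimensional marginals, to a stationary reversible process $Y^\infty$. The function $Y_t^\infty$ has poles $\lambda^\infty(t)$, is a measurable function of them, and has $c'=0$. For $N\leq\infty$ and $q\geq4$,
\begin{equation}\label{eq:mom}
\|Y^N_t(w)\|_q\leq C\big(|w|^{1/2}+|w|N^{-1/3}+q^{1/2}/\eta\big)~,
\end{equation}
and $f(Y^N_t)-\int_0^tL_Nf(Y^N_s)ds$ is a martingale whenever $f$ is a test function or $f\in\A$.
\end{lemma}

\begin{proof}
Integration by parts in \eqref{eq:gbe} gives, for $Y=Y_0^N(w)$,
\[ \E\Big[\Big(Y^2-w+\frac{wY}{N^{1/3}}+\frac{2-\beta}\beta Y'\Big)G\Big]=\frac2\beta\,\E\sum_i\frac{\partial_iG}{\lambda_i-w}~. \]
Take $G=\bar Y^2|Y|^{q-4}$ with $q$ even, and use $\sum|\lambda_i-w|^{-3}\leq|Y|/\eta^2$. By H\"older's inequality, $m=\|Y\|_q$ satisfies $m^2\leq|w|+(|w|N^{-1/3}+C/\eta)m+Cq/\eta^2$. This proves \eqref{eq:mom} for finite $N$, and hence tightness.

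Taking $G=\overline{Y^2-w}$, we see that any limit point satisfies $\|Y(i\eta)^2-i\eta\|_2\leq C\eta^{-1/2}$ for $\eta\geq1$. Thus $Y(2^ni)-\sqrt{2^ni}\to0$ almost surely. Two elements of $\N$ with the same poles differ by an affine function, so the limit is determined by its poles, which are $\lambda^\infty(t)$; also $c'=0$. The bound \eqref{eq:mom}, reversibility, and the martingale identities pass to the limit.
\end{proof}

Accordingly, we regard every field as a family of random elements $Y(x)$ of $\N$.

\begin{lemma}\label{l:coll}
The support of the law of $Y_0^N$ contains a function with a point at which exactly $N\wedge4$ poles coincide.
\end{lemma}

\begin{proof}
For finite $N$, this is clear from \eqref{eq:gbe}. Let $N=\infty$. Choose $Y^*$ in the support and a bounded open interval $I$ containing $r\geq4$ of its poles $\lambda_1^*\geq\dots\geq\lambda_r^*$, with no poles at the endpoints. Given $\mu_1>\dots>\mu_r$ in $I$, let $\Theta$ move the $i$-th pole in $I$ by $h_i=\mu_i-\lambda_i^*$. This map is continuous and injective on a small neighbourhood $U$ of $Y^*$. For finite $N$, it multiplies the density \eqref{eq:gbe} by
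\[ \prod_{i<j\leq r}\Big(\frac{\lambda_i+h_i-\lambda_j-h_j}{\lambda_i-\lambda_j}\Big)^\beta\exp\Big\{-\beta\sum_{i\leq r}\int_{\lambda_i}^{\lambda_i+h_i}\Big(\widetilde Y(u)+\frac u{2N^{1/3}}\Big)du\Big\}~, \]
where $\widetilde Y$ is $Y$ with the poles in $I$ subtracted. This factor is bounded below on $U$, uniformly in $N$. Hence $\mathbb P\{Y^N_0\in\Theta U\}\geq c\,\mathbb P\{Y^N_0\in U\}$. Letting $N\to\infty$, we see that every closed neighbourhood of $\Theta Y^*$ has positive probability. The support is closed, so we may let four of the $\mu_i$ merge.
\end{proof}

\section{Extension to the plane}\label{s:plane}

Call a sequence of points of the plane \emph{monotone} if each of its two coordinates is non-decreasing or non-increasing; these are the sequences that lie, in order, on an $\ell_1$ geodesic.

\begin{lemma}\label{l:plane}
Let $U$ be a smooth function on $\R^N$ with $\nabla^2U\geq c>0$ and bounded derivatives of all orders $\geq2$. Let $X$ be the stationary solution of $dX=dB-\frac12\nabla U(X)dt$. For every $\epsilon>0$, there is a translation-invariant random field on $\epsilon\mathbb Z\times\R$ which, along every monotone sequence, is distributed as $X$ sampled at time increments equal to the $\ell_1$ distances.
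\end{lemma}

\begin{proof}
Let $\mu\propto e^{-U}$, and let $p(x,x')$ be the transition density over time $\epsilon$. The derivative of the stochastic flow solves $\dot J=-\frac12\nabla^2U(X)J$, $J_0=\mathrm{Id}$. Set
\[ O(x,x')=\E\big[J_\epsilon^{T}\mid X_0=x,\ X_\epsilon=x'\big]~. \]
The product $pO$ is the heat kernel of a parabolic system with smooth coefficients, so $O$ is smooth. Its operator norm is at most $e^{-c\epsilon/2}$. Time reversal, and the formula $\nabla\E_xf(X_\epsilon)=\E_xJ_\epsilon^T\nabla f(X_\epsilon)$, give
\begin{equation}\label{eq:bismut}
O(x',x)=O(x,x')^T~,\qquad\nabla_xp(x,x')=-\dv_{x'}\big(p(x,x')O(x,x')\big)~,
\end{equation}
where the divergence is taken row by row.

For $(x_i)_{i\in I}$ indexed by a finite interval of integers, let $\rho$ be the joint density of $(X_{\epsilon i})_{i\in I}$. Define a symmetric block matrix $A$ by
\[ A_{ii}=\mathrm{Id}~,\qquad A_{ij}=O(x_i,x_{i+1})\cdots O(x_{j-1},x_j)\quad(i<j)~. \]
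It is the covariance matrix of a Gaussian Markov chain with uniformly non-degenerate innovations, and is therefore uniformly positive definite.

Fix $i$, and put $S_j=\rho A_{ij}\nabla_{x_j}\log p(x_j,x_{j+1})$ for $j\geq i$, with $S_j=0$ for $j=\max I$. By \eqref{eq:bismut}, $\dv_{x_j}(\rho A_{ij})=S_j-S_{j-1}$ for $j>i$. These terms add up to $-\rho\nabla_{x_i}\log p(x_i,x_{i+1})$. By reversibility, the terms $j<i$ add up to $-\rho\nabla_{x_i}\log p(x_i,x_{i-1})$. (Empty sums are omitted.) Adding the term $j=i$, we get $\sum_j\dv_{x_j}(\rho A_{ij})=-\rho\nabla U(x_i)$. Thus
\[ \frac1{2\rho}\dv(\rho A\nabla)=\frac12\sum_{i,j}A_{ij}:\nabla_i\nabla_j-\frac12\sum_i\nabla U(x_i)\cdot\nabla_i~. \]

This operator generates a non-explosive diffusion $(X_i(t))_{i\in I}$, reversible with respect to $\rho$. The coordinates in any subinterval of $I$ evolve autonomously, by the operator associated with that subinterval. The stationary processes are therefore consistent, and define a translation-invariant field $X_i(t)$, $i\in\mathbb Z$, $t\in\R$.

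Fix a large $n$, and let $\mathcal G_{i,t}$ be generated by $X_j(s)$ with $-n\leq j\leq i$, $s\leq t$. By autonomy, $X_i(\cdot)$ is a copy of $X$ which is Markov with respect to $(\mathcal G_{i,t})_t$. Next, by reversibility and autonomy, the conditional expectation of a $\mathcal G_{i,t}$-measurable variable given $(X_j(t))_{-n\leq j\leq i+1}$ does not depend on $X_{i+1}(t)$. Hence the conditional density of $X_{i+1}(t)$ given $\mathcal G_{i,t}$ is the same as given $(X_j(t))_{-n\leq j\leq i}$, namely $p(X_i(t),\cdot)$. These two facts prove the claim for sequences increasing in both coordinates. The other cases follow by reversing $t$, or the order of the sequence.
\end{proof}

\section{Jordan algebras}\label{s:jordan}

\begin{lemma}\label{l:jordan}
Let $V$ be a finite-dimensional Euclidean space, let $k\geq2$, and let $\pi:\S_k\to\R[V]$ be a unital algebra homomorphism such that
\[ \tfrac12\Delta\,\pi(p)=\pi(\D p)\quad(p\in\S_k)~,\qquad\pi(p_2)=|u|^2~. \]
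Then $V$ is a simple Euclidean Jordan algebra of rank $k$ and Peirce constant $\beta$, with $\langle u,v\rangle=\tr(u\circ v)$ and $\pi(p_m)=\tr u^m$.
\end{lemma}

\begin{proof}
Put $\pi_m=\pi(p_m)$. The map $\pi$ intertwines the operators $\Gamma$, so
\begin{equation}\label{eq:ml}
\langle\nabla\pi_m,\nabla\pi_l\rangle=ml\,\pi_{m+l-2}~.
\end{equation}
The case $l=2$ shows that $\pi_m$ is homogeneous of degree $m$. Define a commutative product by requiring that $\langle u\circ v,z\rangle$ be the symmetric trilinear form of $\pi_3$. Write $\pi_1=\langle e,u\rangle$. By \eqref{eq:ml} for $(1,3)$, the element $e$ is a unit.

Set $u^2=u\circ u$, $u^3=u\circ u^2$, $a=u\circ u^3$, and $b=u^2\circ u^2$. Alternating differentiation with \eqref{eq:ml}, we find
\begin{gather*}
\nabla\pi_3=3u^2~,\quad\pi_4=|u^2|^2~,\quad\nabla\pi_4=4u^3~,\quad\pi_5=\langle u^2,u^3\rangle~,\\
\nabla\pi_5=4a+b~,\quad\pi_6=|u^3|^2=\langle u^2,a\rangle~.
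\end{gather*}
The pair $(3,5)$ now gives $\pi_6=\langle u^2,b\rangle$. Differentiating the two expressions for $\pi_6$,
\[ \nabla\pi_6=6\,u\circ b=2\,u^2\circ u^3+4\,u\circ a~. \]
Let $\gamma=\langle u^2\circ u^3,u^3\rangle$. The pairs $(4,6)$ and $(5,5)$ give
\[ \langle a,b\rangle=\pi_8~,\qquad\gamma+2|a|^2=3\pi_8~,\qquad16|a|^2+|b|^2=17\pi_8~. \]
The pair $(3,6)$ gives $\pi_7=\langle u^3,b\rangle$. Differentiating this in the direction $u^2$, we obtain $7\pi_8=\langle2a+b,b\rangle+4\gamma$. These four equations force $|a|^2=|b|^2=\langle a,b\rangle$, that is, $u\circ u^3=u^2\circ u^2$.

A commutative real algebra with this identity is power-associative \cite{Al}. Ours is formally real, since $\langle e,u^2\rangle=|u|^2$. A finite-dimensional formally real commutative power-associative algebra is a Jordan algebra \cite{JNW}. By \eqref{eq:ml} with $l=3$ and induction, $\pi_m=\langle e,u^m\rangle$.

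It remains to find the rank and the Peirce constant. Let $c_1,\dots,c_r$ be a Jordan frame, let $\omega_i=|c_i|^2>0$, and let $d_{ij}$ be the dimensions of the Peirce spaces $V_{ij}$. For a polynomial $g$, the gradient of $\langle e,g(u)\rangle$ is $g'(u)$. At $u=\sum a_ic_i$ with distinct $a_i$, the differential of $g'(u)$ acts on $c_i$ by $g''(a_i)$, and on $V_{ij}$ by the divided difference $g'[a_i,a_j]$. Thus the assumption on the Laplacian, applied to $\sum g(\lambda_i)$, reads
\[ \sum_ig''(a_i)+\sum_{i<j}d_{ij}\,g'[a_i,a_j]=\Big(1-\frac\beta2\Big)\sum_i\omega_i\,g''(a_i)+\frac\beta2\sum_{i,j}\omega_i\omega_j\,g'[a_i,a_j]~. \]
The numbers $g'(a_i)$ and $g''(a_i)$ can be prescribed freely. The coefficient of $g''(a_i)$ gives $(\omega_i-1)(1+\beta\omega_i/2)=0$. Hence $\omega_i=1$, and $r=|e|^2=k$. The coefficient of $g'(a_i)$ then gives $\sum_{j\neq i}(d_{ij}-\beta)/(a_i-a_j)=0$ for all choices of the $a_j$, whence $d_{ij}=\beta$. As all the $V_{ij}$ are non-zero, $V$ is simple.
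\end{proof}

\section{Reduction to finitely many particles}\label{s:l1}

For a family indexed by sets, denote by $\F_z$ the $\sigma$-algebra generated by the members whose index is \emph{disjoint} from $z$. In this section, we prove two lemmata.

\begin{lemma}\label{l:blow}
Suppose that an $(N,\beta)$-field exists on $\ell_1^d$ for every $d$, and let $k=N\wedge4$. Then there are random $k$-tuples of real numbers $\Lambda(x)$, indexed by the finite sets $x\subset\mathbb N$ and having all moments, such that $\Lambda(\varnothing)=0$ and
\begin{equation}\label{eq:mart}
\E\big[p(\Lambda(x\cup\{b\}))\mid\F_{\{b\}}\big]=(e^{\D}p)(\Lambda(x))\qquad(p\in\S_k,\ b\notin x)~.
\end{equation}
\end{lemma}

\begin{lemma}\label{l:tensor}
If a family as in Lemma~\ref{l:blow} exists, then $D=k+\beta\binom k2$ is an integer, and there is a homomorphism $\pi:\S_k\to\R[\R^D]$ satisfying the assumptions of Lemma~\ref{l:jordan}.
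\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:blow}]
\emph{Step 1: the martingale property.} Let $\mathcal I$ consist of the finite unions of intervals $[a,a')\subset[0,\infty)$ with dyadic rational endpoints, the distance being the length of the symmetric difference. Finite subsets of $\mathcal I$ embed in the spaces $\ell_1^d$, so by compactness there is a field $Y(x)$, $x\in\mathcal I$. Average its law over the permutations of the dyadic intervals of length $2^{-n}$ in $[0,n)$, and let $n\to\infty$ along a subsequence. We obtain a field invariant under all such permutations.

Let $J=[a,a+\tau)$ be disjoint from $x$, and put $x_s=x\cup[a,a+s)$. For a test function $f$, let
\[ M_J=f(Y(x_\tau))-f(Y(x))-\int_0^\tau L_Nf(Y(x_s))\,ds~; \]
the integral is an $L^2$ limit of dyadic Riemann sums. If $J'$ is a translate of $J$ disjoint from $x\cup J$, then $\E M_J\overline{M_{J'}}$ involves only pairs of points. The two arms issuing from $x$ form a geodesic, so this expectation can be computed for the process $Y^N$, with one arm in the future and one in the past. It vanishes by Lemma~\ref{l:Y}.

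Let $Z$ be a bounded function of finitely many $Y(y)$ with $y\cap J=\varnothing$. Choose disjoint translates $J_1,\dots,J_r$ far to the right. By invariance and orthogonality, $\E ZM_J=\frac1r\sum_l\E ZM_{J_l}=O(r^{-1/2})$. Therefore, for every bounded $\F_J$-measurable $Z$,
\begin{equation}\label{eq:weak}
\E Zf(Y(x_\tau))=\E Zf(Y(x))+\int_0^\tau\E Z\,L_Nf(Y(x_s))\,ds~.
\end{equation}

\emph{Step 2: magnifying a collision.} Let $a_0$ be the point provided by Lemma~\ref{l:coll}. For $\epsilon=2^{-n}$, put
\[ Y^\epsilon(x;w)=\epsilon\,Y(\epsilon^2x;a_0+\epsilon w)~. \]
Given any neighbourhood of the function $-k/w$, the event that $Y^\epsilon(\varnothing)$ lies in it has positive probability for small $\epsilon$. Condition on such events, for neighbourhoods shrinking to $-k/w$ as $\epsilon\to0$. They belong to every $\F_J$, so the conditioned fields satisfy \eqref{eq:weak} with rescaled operators $L^\epsilon$. For every test function, $L^\epsilon f\to L^0f$ uniformly, where $L^0$ has the same $\Gamma$ as in \eqref{eq:L} and
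\[ L^0Y=\frac\beta2YY'+\frac{2-\beta}4Y''~. \]

Pass to a subsequential limit with values in the one-point compactification of $\N$; denote it again by $Y(x)$. The integrands in \eqref{eq:weak} are equicontinuous in $s$, because $L^0f$ can be approximated uniformly by test functions, to which \eqref{eq:weak} applies. Hence the limit satisfies \eqref{eq:weak} with $L^0$, and $Y(\varnothing)=-k/w$.

\emph{Step 3: the limit has $k$ particles.} Let $\zeta=-i\eta Y(i\eta)$. On $\{|\zeta|\leq R\}$, we have $|L^0\zeta|+\Gamma(\zeta,\bar\zeta)\leq C_R\eta^{-2}$. Build $x$ from $\varnothing$ one interval at a time, and apply \eqref{eq:weak} to $\varphi(\zeta)$, where $\varphi$ is a bump function at $k$. This shows that $Y(x)\in\N$ almost surely, and that $-i\eta Y(x;i\eta)\to k$ in probability as $\eta\to\infty$. The real part of this quantity is $c'\eta^2+\sum\eta^2/(\lambda_i^2+\eta^2)$. Thus $c'=0$ and there are exactly $k$ poles. The additive constant vanishes as well, and so
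\[ Y(x;w)=\sum_{i=1}^k(\lambda_i(x)-w)^{-1}~. \]

On these functions, every smooth compactly supported function of $p_1,\dots,p_k$ agrees with a test function. Indeed, evaluation at $2k$ distinct points is injective on the compact set of sums of at most $k$ terms $(\lambda_i-w)^{-1}$, and is an immersion as a function of the coefficients of $\prod(w-\lambda_i)$. It remains to use local smooth inverses and a partition of unity. Moreover, $L^0=\D$ there.

Applying \eqref{eq:weak} to truncations of $(1+p_2)^m$ and using Gronwall's lemma, we bound all the moments of $p_2(\Lambda(x))$ in terms of the length of $x$. Hence \eqref{eq:weak} extends to $\S_k$. Since $\D$ lowers the degree, iteration yields \eqref{eq:mart} for unions of unit intervals.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:tensor}]
Let $p,q$ be homogeneous of degrees $m,m'$, and write $F_p(x)=p(\Lambda(x))$. For $z$ disjoint from $x$, define
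\[ \delta_zF_p(x)=\sum_{z'\subset z}(-1)^{|z\setminus z'|}F_p(x\cup z')~,\qquad T_p(z)=\delta_zF_p(\varnothing)~. \]
For $z_1,z_2\subset z$, repeated use of \eqref{eq:mart} shows that $\E[F_p(x\cup z_1)F_q(x\cup z_2)\mid\F_z]$ is the value at $\Lambda(x)$ of
\[ e^{|z_1\cap z_2|\D}\big(e^{|z_1\setminus z_2|\D}p\cdot e^{|z_2\setminus z_1|\D}q\big)~. \]
Let $\D_0,\D_1,\D_2$ act on bilinear maps $\S_k\times\S_k\to\S_k$ by applying $\D$ to the value, to the first argument, and to the second argument. These operators commute, and each lowers the degree by two. Summing with signs, we get for $|z|=j$:
\begin{equation}\label{eq:tripod}
\E\big[\delta_zF_p(x)\,\delta_zF_q(x)\mid\F_z\big]=F_r(x)~,\qquad r=\big[(e^{\D_0}-e^{\D_1}-e^{\D_2}+1)^j\,\Gamma_0\big](p,q)~.
\end{equation}
Here $r$ is $\Gamma_j(p,q)$, of degree $m+m'-2j$, plus terms of lower degree. Taking $q=p$ and $j>m$, we find that $\delta_zF_p=0$ whenever $|z|>m$.

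Now let $j\leq m\wedge m'$. Apply $\delta_y$ to \eqref{eq:tripod} at $x=\varnothing$, where $y\cap z=\varnothing$ and $|y|=m+m'-2j$. Only the terms of top degree survive:
\begin{equation}\label{eq:top}
\E\Big[\sum_{y_1\sqcup y_2=y,\ |y_1|=m-j}T_p(y_1\cup z)\,T_q(y_2\cup z)\ \Big|\ \F_z\Big]=T_{\Gamma_j(p,q)}(y)~.
\end{equation}
For fixed $y$, the differences between the sum in \eqref{eq:top} and its conditional expectation are orthogonal for disjoint sets $z$. They vanish if $j=0$. All the moments of the variables $T_p(z)$ are bounded uniformly in $z$, by \eqref{eq:mart}.

Define random homogeneous polynomials on $\R^n$ by
\[ \pi_n(p)=n^{-m/2}\sum_{z\subset\{1,\dots,n\},\,|z|=m}T_p(z)\prod_{b\in z}u_b~. \]
Identifying such polynomials with symmetric tensors, we claim that
\begin{equation}\label{eq:approx}
\E\,\big\|\langle\nabla^j\pi_n(p),\nabla^j\pi_n(q)\rangle-\pi_n(\Gamma_j(p,q))\big\|^2=O(1/n)~.
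\end{equation}
Indeed, put $l=m+m'-2j$. Each multilinear coefficient of the first term is $n^{-l/2}(1+O(1/n))$ times the average over $z$ of the sum in \eqref{eq:top}. This average differs from the right-hand side of \eqref{eq:top} by $O(n^{-1/2})$ in $L^2$. There are $O(n^{l-1})$ other coefficients, each of size $O(n^{-l/2})$ in $L^2$.

Choose a subsequence and a realisation for which the errors in \eqref{eq:approx} tend to zero for all $p,q$ in a basis and all $j$. The case $j=m$, $q=p$ shows that the norms $\|\pi_n(p)\|$ are bounded. Write $\pi_n(p_2)=\langle u,Q_nu\rangle$. By \eqref{eq:euler},
\[ \|Q_n^2-Q_n\|\to0~,\qquad\|Q_n\|^2\to D~. \]
Thus $\|Q_n-\Pi_n\|\to0$, where $\Pi_n$ is the spectral projection of $Q_n$ for $(\frac12,\infty)$. In particular, $D$ is an integer, equal to the rank of $\Pi_n$ for large $n$.

The first identity in \eqref{eq:euler} now gives $\langle\Pi_nu,\nabla\pi_n(p)\rangle=m\pi_n(p)+o(1)$. In other words, the operator which counts the degree in the variables of $\ker\Pi_n$ almost annihilates $\pi_n(p)$. It is self-adjoint with integer spectrum, so $\|\pi_n(p)-\pi_n(p)\circ\Pi_n\|\to0$.

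Identify the range of $\Pi_n$ with $\R^D$, and let $\pi(p)$ be a subsequential limit of the restrictions of $\pi_n(p)$. Contractions are continuous in the Hilbert--Schmidt norm, uniformly in $n$. Hence $\pi$ is a homomorphism (the case $j=0$), $\pi(p_2)=|u|^2$, and $2\Delta\pi(p)=\pi(4\D p)$ (the case $j=2$, $q=p_2$; for $m\leq1$ both sides vanish).
\end{proof}

\section{Taylor series of a field on Hilbert space}\label{s:hilbert}

In this section, $Y(x)$ is an Airy$_\beta$ field on $\R^\infty$ and $L=L_\infty$. For $f\in\A$, we write $f[x]=f(Y(x))$ and
\[ f_n(u)=f[u/\sqrt n]\qquad(u\in\R^n)~. \]

\begin{lemma}\label{l:smooth}
Let $f,g\in\A$. The map $x\mapsto f[x]$ is smooth from $\R^n$ to every $L^q$. Its partial derivatives are bounded in terms of $f$, $q$, and their order, and
\begin{equation}\label{eq:L2}
\|\partial^\alpha f[x]\|_2^2\leq2^jj!\ \E\,\Gamma_j(f,\bar f)\qquad(j=|\alpha|)~.
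\end{equation}
For all $i,j\geq0$, the norms of the tensors
\[ \nabla^i\big(\Delta^jf_n-((2L)^jf)_n\big)(0)~,\qquad\nabla^i\big(\langle\nabla^jf_n,\nabla^jg_n\rangle-\Gamma_j(f,g)_n\big)(0) \]
tend to zero in every $L^q$ as $n\to\infty$.
\end{lemma}

\begin{lemma}\label{l:jets}
Let $f^1,\dots,f^r\in\A$. Consider a complete contraction of the tensors $\nabla^{j_a}f^a_n(0)$ in which no tensor is contracted with itself. Along a subsequence, it converges almost surely to a function of $Y(0)$ which does not depend on the field.
\end{lemma}

\begin{lemma}\label{l:anal}
Let $\beta\in\{1,2,4\}$, and let $\ell_a=\sum_ie^{-(\lambda_i-a)^2}$, $a\in\R$. Then $\|\ell_a\|_q\leq C_a\sqrt q$, and $x\mapsto\ell_a[x]$ is real-analytic from $\R^n$ to every $L^q$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:smooth}]
The function $\E f(Y^\infty_t)\overline{f(Y^\infty_0)}$ is a limit of completely monotone functions, and so has the form $\int e^{-\theta t}\nu(d\theta)$. By Lemma~\ref{l:Y}, replacing either copy of $f$ by $Lf$ multiplies $\nu$ by $-\theta$. In particular, $\nu$ has all moments. Let $\xi_1,\xi_2,\dots$ be independent standard Gaussian variables. By \eqref{eq:field},
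\[ f[x]\mapsto e^{i\sqrt{2\theta}\langle x,\xi\rangle}~,\qquad(Lf)[x]\mapsto-\theta e^{i\sqrt{2\theta}\langle x,\xi\rangle} \]
is an isometry into the space $L^2$ of $\nu$ times the law of $\xi$. Thus $f[x]$ is smooth in $L^2$, and every partial derivative of
\[ E_n=\frac1{2n}\sum_{b\leq n}\partial_b^2f[x]-(Lf)[x] \]
is $O(n^{-1/2})$ in $L^2$.

To pass to $L^q$, restrict $f[x]$ to the coordinates involved in a given derivative, and decompose it into Littlewood--Paley pieces. The piece at frequency $2^K$ is $O(2^{-Kr})$ in $L^2$ for every $r$, and $O(1)$ in $L^{2q}$ by \eqref{eq:mom}. By H\"older's inequality, it is $O(2^{-Kr})$ in $L^q$ for every $r$. This proves smoothness in $L^q$, with the stated bounds.

Call a sequence of fields negligible if its partial derivatives of each order tend to zero uniformly in every $L^q$. By interpolation, $E_n$ is negligible. This property is preserved by differentiation, by averaging over coordinates, and by multiplication by derivatives of fields $g[x]$. The recursion defining $\Gamma_j$ holds exactly for $\frac1{2n}\sum\partial_b^2$. By induction on $j$, the two differences in the lemma are negligible. The squared norm of $\nabla^i$ in the variable $u$ is the average of the squares of the partial derivatives of order $i$ in $x$, and the last claim follows.

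Finally, $\E\,\Gamma_j(f,\bar f)=\lim\E\|\nabla^jf_n(0)\|^2=\int(2\theta)^jd\nu$. Since $\E\xi^{2\alpha}\leq2^jj!$, this gives \eqref{eq:L2}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:jets}]
Replace $\A$ by a countable subring which contains $f^1,\dots,f^r$ and the evaluations $Y^{(a)}(w)$ for a dense set of $w$ (including those that occur in $f^1,\dots,f^r$), and is closed under $L$, conjugation, and multiplication by $\mathbb Q(i)$. Along a subsequence, the convergence in Lemma~\ref{l:smooth} holds almost surely for all its elements. Fix such a realisation for which $Y=Y(0)$ has simple poles $\lambda_1>\lambda_2>\cdots$. Define the seminorms
\[ |f|_j=\Gamma_j(f,\bar f)(Y)^{1/2}=\lim_n\|\nabla^jf_n(0)\|~. \]
By the Leibniz rule, multiplication and the operations $\Gamma_j$ extend continuously to the completion $\overline\A$.

\emph{Step 1: a limiting Hilbert space.} Fix a non-principal ultrafilter, and let $\mathcal H$ be the ultraproduct of the spaces $\R^n$. The tensors $\nabla^jf_n(0)$ define Hilbert--Schmidt forms on $\mathcal H$, of norm at most $|f|_j$. Let $\hat f$ be the formal Taylor series on $\mathcal H$ with these derivatives. All the calculus below is that of formal series; note that $|Z|^2=0$ implies $Z=0$, as one sees from the term of lowest order. The map $f\mapsto\hat f$ is a homomorphism, and
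\begin{equation}\label{eq:hat}
\langle\nabla\hat f,\nabla\hat g\rangle=\widehat{\Gamma(f,g)}~,\qquad2\tr(\nabla^2\hat f)^3=\big[\Gamma_2(\Gamma(f,f),f)-\Gamma(f,\Gamma_2(f,f))\big]^\wedge~.
\end{equation}
The second formula is an identity for smooth functions on $\R^n$, checked by expanding its right-hand side. It survives the limit because a matrix of bounded Hilbert--Schmidt norm is within $O(\varrho^{-1/6})$ of a matrix of rank $\varrho$ in the Schatten $3$-norm. (Traces of squares need not survive; this is why we use cubes.) Both formulae extend to $\overline\A$.

\emph{Step 2: individual eigenvalues.} Choose constants $c_K$ so that $Y_K=c_K+\sum_{i\leq K}(\lambda_i-w)^{-1}$ converges to $Y$. On functions of this form,
\[ L=\D-\frac\beta2\,c\sum_i\partial_i-\frac\beta4\,\partial_c~. \]
The last two terms form a derivation commuting with $\D$, and so do not contribute to $\Gamma_j$. Therefore
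\begin{equation}\label{eq:trunc}
\Gamma_j(f,g)(Y)=\lim_{K\to\infty}\Gamma_j^{\D}(f,g)(Y_K)~.
\end{equation}
If $f,g$ are products of values $Y(w_a)$, the terms on the right are holomorphic in the $w_a$ away from the poles, and converge locally uniformly there. Off the diagonals this is because $\Gamma_j$ is a polynomial in derivatives of $Y$ and in the $(w_a-w_b)^{-1}$; it extends across them by Cauchy's formula.

Consequently, $\overline\A$ contains $Y(w)$ for every $w$ which is not a pole, and contour integrals of products of such elements. In particular, it contains $\lambda_i=-\frac1{2\pi i}\oint wY(w)dw$, the functions $(\lambda_i-\lambda_j)^{-1}$, and, for fixed $k\geq2$,
\[ \widetilde Y(w)=Y(w)-\sum_{i\leq k}\frac1{\lambda_i-w}~,\qquad\sum_{l>k}\frac1{(\lambda_l-\lambda_i)^m}=\frac1{2\pi i}\oint\frac{\widetilde Y(w)\,dw}{(w-\lambda_i)^m}\quad(i\leq k,\ m\geq2)~. \]
By \eqref{eq:trunc}, an identity between such elements holds as soon as it holds near $Y_K$ for all large $K$. For example, $\Gamma(\lambda_i,\cdot)$ acts as $\partial_i$. We now drop the hats on the $\lambda_i$, and put $n_i=\nabla\lambda_i$, $A_i=\nabla^2\lambda_i$. Then $\langle n_i,n_j\rangle=\delta_{ij}$, whence
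\begin{equation}\label{eq:ric}
A_in_i=0~,\qquad\nabla_{n_i}A_i=-A_i^2~.
\end{equation}

Suppose that a real series $G$ satisfies $\langle n_i,\nabla G\rangle=0$ and $\langle n_i,\nabla|\nabla G|^2\rangle=0$. We claim that $A_i\nabla G=0$. Put $v=\nabla G$ and $Z=\nabla^2G\,n_i$. The first assumption gives $A_iv+\nabla^2G\,n_i=0$. Differentiating the second along $n_i$ gives $\nabla^3G(n_i,n_i,v)=-|Z|^2$. Now differentiate $A_iv+\nabla^2G\,n_i=0$ along $n_i$, and pair with $v$. By \eqref{eq:ric}, the result is $-3|Z|^2=0$, as required. Applying this to $\lambda_j$ and to the real and imaginary parts of $\widetilde Y(w)$, we obtain
\begin{equation}\label{eq:flat}
A_in_j=0~,\qquad A_i\nabla\widetilde Y(w)=0\qquad(i,j\leq k)~.
\end{equation}

\emph{Step 3: the Hessians.} For $t\in\R^k$, put $\lambda_t=\sum t_i\lambda_i$ and $A_t=\sum t_iA_i$. Set $t_j=0$ for $j>k$, and $\kappa_{ij}=(t_i-t_j)/(\lambda_i-\lambda_j)$. Then $\Gamma(\lambda_t,\lambda_t)$ is constant, $\Gamma_2(\lambda_t,\lambda_t)=\beta\sum_{i<j}\kappa_{ij}^2$, and $\Gamma(\lambda_t,\kappa_{ij})=-\kappa_{ij}^2$. Thus \eqref{eq:hat} gives the case $m=3$ of
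\begin{equation}\label{eq:traces}
\tr A_t^m=\beta\sum_{i<j}\kappa_{ij}^m\qquad(m\geq3)~.
\end{equation}
The other cases follow by differentiating along $\nabla\lambda_t$, since $\nabla_{\nabla\lambda_t}A_t=-A_t^2$.

Choose a number $s$ strictly between the values of $\lambda_{k+1}$ and $\lambda_k$ at the origin, and let $B=\sum_{i\leq k}(\lambda_i-s)A_i$. Both sides of \eqref{eq:traces} are polynomials in $t$. Substitute $t_i=\lambda_i-s$ in this identity and in its derivative with respect to $t_i$. The pairs $i<j\leq k$ have $\kappa_{ij}=1$. The remaining pairs are given by the contour integrals of Step~2, over circles with radii between $\lambda_i-s$ and $\lambda_i-\lambda_{k+1}$. Their contribution to each Taylor coefficient decays exponentially in $m$. Hence, coefficient by coefficient,
\begin{equation}\label{eq:limits}
\tr B^m\to\beta\tbinom k2~,\qquad\tr B^mA_i\to\beta\sum_{j\leq k,\,j\neq i}\frac1{\lambda_i-\lambda_j}\qquad(m\to\infty)~.
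\end{equation}

In particular, the compact self-adjoint operator $B(0)$ has spectrum in $(-1,1]$, and $1$ is an eigenvalue of multiplicity $\beta\binom k2$. Let $\Pi=\frac1{2\pi i}\oint(\zeta-B)^{-1}d\zeta$ be the formal Riesz projection for a small circle around $1$. The coefficients of $B^m(1-\Pi)$ tend to zero in trace norm. Hence $\tr\Pi B^m(B-1)^2\to0$.

If $(B-1)\Pi$ had a non-zero term of lowest order, its squared norm would be a coefficient of this trace, for every $m$. Therefore $B\Pi=\Pi$, and $\tr\Pi A_i$ equals the second limit in \eqref{eq:limits}.

\emph{Step 4: a flat slice.} Let
\[ P=\Pi+\sum_{i\leq k}n_i\otimes n_i~,\qquad S=B+\sum_{i\leq k}n_i\otimes n_i=\tfrac12\nabla^2\sum_{i\leq k}(\lambda_i-s)^2~. \]
By \eqref{eq:flat}, $P$ is a formal orthogonal projection of rank $D$. We have $SP=P$, and $1-S$ is invertible on the range of $1-P$. Differentiation along a vector $z$ gives $(\nabla_zS)P=(1-S)\nabla_zP$, so that $P(\nabla_zS)P=0$ for every $z$.

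The tensor $\nabla S$ is totally symmetric. Thus $(\nabla_{Pv}S)P=0$ for every $v$, and so $(1-P)\nabla_{Pv}P=0$. Together with its adjoint and the identity $P(\nabla P)P=0$, this yields $\nabla_{Pv}P=0$.

Let $V=P(0)\mathcal H$. We claim that $P$ is constant on $V$. Otherwise, the restriction $R$ of $P-P(0)$ to $V$ has some order $m\geq1$. For $v\in V$, we have $\nabla_vR=-\nabla_{Rv}P$. The right-hand side has order at least $m$, while the left-hand side has order $m-1$ for some $v$. This is a contradiction.

Consequently, the restrictions of $\lambda_1,\dots,\lambda_k$ to $V$ satisfy
\[ \langle\nabla\lambda_i,\nabla\lambda_j\rangle=\delta_{ij}~,\qquad\Delta_V\lambda_i=\tr PA_i=\beta\sum_{j\leq k,\,j\neq i}\frac1{\lambda_i-\lambda_j}~. \]
Thus $p\mapsto p(\lambda)$ intertwines $\D$ with $\frac12\Delta_V$, and hence intertwines all the $\Gamma_j$. If $p$ has degree $m$, then $\Gamma_{m+1}(p,p)=0$, so $p(\lambda)$ is a polynomial on $V$ of degree at most $m$. In particular, $p_1(\lambda)$ is affine, and the Hessian of $p_2(\lambda)$ is $2S|_V=2\,\mathrm{Id}$. Since $|\nabla p_2|^2=4p_2$, we get $p_2(\lambda)=|u_0+u|^2$ for some $u_0\in V$.

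By Lemma~\ref{l:jordan}, $V$ is the Jordan algebra of rank $k$ and Peirce constant $\beta$, and the $\lambda_i$ are the Taylor series of the eigenvalues of $u_0+u$. Also $S\nabla\widetilde Y(w)=0$ by \eqref{eq:flat}, so $\widetilde Y(w)$ is constant on $V$.

\emph{Step 5: the slices exhaust the tensors.} Let $f=Y^{(a)}(w)$ and $j\geq1$. We have shown that the restriction of $\nabla^j\hat f(0)$ to $V$ is the $j$-th derivative of $\partial_w^a\tr(u-w)^{-1}$ at $u_0$. Its squared norm is $\Gamma_j^\D(f,\bar f)(Y_k)$. By \eqref{eq:trunc}, this tends to $|f|_j^2$ as $k\to\infty$.

Represent an orthonormal basis of $V$ by orthonormal vectors of $\R^n$. By Pythagoras' theorem, the distance from $\nabla^jf_n(0)$ to its restriction to their span tends to zero, when first $n\to\infty$ along the ultrafilter and then $k\to\infty$. By the Leibniz rule, the same holds for every element of our subring.

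A complete contraction without self-contractions is bounded by the product of the norms of the tensors. Its limit along the ultrafilter is therefore the limit, as $k\to\infty$, of the corresponding contractions in $V$. Up to isomorphism, the pair $(V,u_0)$ is determined by $\beta$ and $\lambda_1,\dots,\lambda_k$. So the limit depends only on $Y$, and not on the field or on the ultrafilter.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:anal}]
For every $\eta>0$,
\begin{equation}\label{eq:contour}
\ell_a=\frac1{2\pi i}\Big(\int_{\R+i\eta}-\int_{\R-i\eta}\Big)e^{-(w-a)^2}Y(w)\,dw~.
\end{equation}
Taking $\eta=1$ and using \eqref{eq:mom}, we obtain the bound on the moments.

Let $H$ be a complex Hermitian matrix, let $R=(H-w)^{-1}$, and let $\tau=\tr R^*R$. Up to a sign, the $j$-th derivative of $\tr\log(H-w)$ is the tensor $R^{\otimes j}\sum_\sigma P_\sigma$, where $P_\sigma$ runs over the operators which permute the $j$ factors in a single cycle. Its squared norm is at most
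\[ (j-1)!\sum_{\sigma\in S_j}\ \prod_{\text{cycles }c\text{ of }\sigma}\tr(R^*R)^{|c|}\leq(j-1)!\,(\tau+j/\eta^2)^j~, \]
since $\tr(R^*R)^m\leq\tau\eta^{2-2m}$. Restriction to a subspace decreases the norm, so the same bound holds, up to a factor $C^j$, for real and for quaternionic matrices. Cauchy's estimate in $w$ and \eqref{eq:trunc} now give
\[ \Gamma_j\big(Y(w),Y(\bar w)\big)\leq C^jj!\,\big(|Y(w)|/\eta+j/\eta^2\big)^j\qquad(\eta\geq1)~. \]

Choose $\eta=\sqrt j$. By \eqref{eq:mom} and \eqref{eq:L2}, $\|\partial^\alpha Y(x;w)\|_2\leq C^jj!\,e^{|\operatorname{Re}w|}$ for $|\alpha|=j\geq1$. Hence \eqref{eq:contour} gives $\|\partial^\alpha\ell_a[x]\|_2\leq C_a^jj!$. The Littlewood--Paley piece of $\ell_a[x]$ at frequency $2^K$ is thus $O(e^{-c2^K})$ in $L^2$. By H\"older's inequality, the same holds in every $L^q$, with a smaller $c$. This implies analyticity.
\end{proof}

\section{Proofs of the theorems}\label{s:pf}

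\begin{proof}[Proof of Theorem~\ref{thm:plane}]
Say that a stationary process \emph{extends} if there is a translation-invariant field on the dyadic points of the plane which is distributed as this process along every monotone sequence. By tightness, this property is preserved under convergence of finite-dimensional marginals. Letting $\epsilon=2^{-n}\to0$ in Lemma~\ref{l:plane}, we see that the diffusions of that lemma extend.

Let $N<\infty$. Choose a smooth convex function $g$ which equals $-\log$ on $[1,\infty)$ and is affine on $(-\infty,0]$. Apply the above to
\[ U_n=\beta\sum_{i<j}g\big(n(\lambda_i-\lambda_j)\big)+\frac\beta{4N^{1/3}}\sum_i(\lambda_i+2N^{2/3})^2~. \]
The measures $\mu_n\propto e^{-U_n}$ converge to \eqref{eq:gbe}, together with all their moments. Let $\mathcal L_n$ be the corresponding generators, and $\mathcal L$ the generator of \eqref{eq:dbm}. For a symmetric polynomial $p$, with $v=\lambda_i-\lambda_j$ in each term,
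\[ (\mathcal L_n-\mathcal L)p=-\frac\beta2\sum_{i<j}\big(nv\,g'(nv)+1\big)\frac{(\partial_i-\partial_j)p}{v}~. \]
The first factor vanishes for $v\geq1/n$. Elsewhere it is $O(1+n|v|)$, while the density of $\mu_n$ contains a factor $O(e^{-cn|v|})$. So this difference tends to zero in every $L^q(\mu_n)$.

The operator $\mathcal L$ preserves the symmetric polynomials of bounded degree. By Duhamel's formula, $\|e^{t\mathcal L_n}p-e^{t\mathcal L}p\|_{L^q(\mu_n)}\to0$. Thus the multi-time moments of symmetric polynomials converge, and they determine the limit because its tails are Gaussian. Hence $\lambda^N$ extends, and so does its limit $\lambda^\infty$.

For the diffusions of Lemma~\ref{l:plane}, adding the forward and backward equations writes $2(X_t-X_0)$ as a difference of two Brownian increments. Therefore the sixth moment of each coordinate of $X_t-X_0$ is at most $15|t|^3$. This bound passes to the limits by Fatou's lemma. By Kolmogorov's criterion, each $\lambda_j$ extends continuously from the dyadic points to the plane. Translation invariance and the laws along geodesics follow by continuity.
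\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
If fields exist on $\ell_1^d$ for every $d$, then Lemmata~\ref{l:blow}, \ref{l:tensor}, and \ref{l:jordan} produce a simple Euclidean Jordan algebra of rank $N\wedge4$ and Peirce constant $\beta$. Its classification gives \eqref{eq:list} for finite $N$, and $\beta\in\{1,2,4\}$ for $N=\infty$.

Conversely, Example~1 provides the fields for finite $N$. For $\beta\in\{1,2,4\}$, take a subsequential limit as $N\to\infty$ on the rational points, and extend it by continuity in probability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
An invariant field is obtained from Example~1 as in the previous proof. To prove uniqueness, consider an arbitrary invariant field and its mixed moments
\[ \Phi(x_1,\dots,x_r)=\E\prod_{a=1}^rf^a[x_a]\qquad(f^a\in\A)~. \]
By Lemma~\ref{l:smooth}, $\Phi$ is smooth. Each homogeneous term of its Taylor series at the origin is orthogonally invariant, and so is a polynomial in the inner products $\langle x_a,x_b\rangle$. View a monomial as a multigraph on $\{1,\dots,r\}$, with loops allowed. Its coefficient is a fixed multiple of
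\[ \E\prod_{a=1}^r\partial_{z_a}f^a[0]~, \]
where the edges are labelled by distinct coordinates and $z_a$ lists the labels of the half-edges at $a$.

This expectation does not depend on the labels. Average it over labels in $\{1,\dots,n\}$; coinciding labels contribute $O(1/n)$. We obtain the expectation of a complete contraction of tensors $\nabla^{j_a}\Delta^{l_a}f_n^a(0)$, where $l_a$ is the number of loops at $a$. By Lemma~\ref{l:smooth}, we may replace $\Delta$ by $2L$, and the contraction is bounded in $L^2$. By Lemma~\ref{l:jets}, the limit of its expectation is the same for all fields. Thus the Taylor series of $\Phi$ at the origin does not depend on the field.

For $f=Y(w)$ with $\eta=1$, the bounds of Lemma~\ref{l:smooth} grow polynomially in $|w|$, by \eqref{eq:mom}. We may therefore differentiate under the integral in \eqref{eq:contour}. The Taylor series of $\E\prod_b\ell_{a_b}[x_b]$ is then also independent of the field. By Lemma~\ref{l:anal}, this function is real-analytic on $(\R^n)^r$ for every $n$, so it is itself independent of the field.

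The variables $\ell_a[x]$ have Gaussian tails, and hence their joint law is determined by these moments. Finally, the numbers $\ell_a$, $a\in\mathbb Q$, determine the configuration $(\lambda_i)$. Thus any two invariant fields have the same finite-dimensional marginals.
\end{proof}

\end{document}
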